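# Parallel sampling via counting takes $\widetilde\Theta(\sqrt n)$ rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anari, Gao and Rubinstein asked how many rounds of polynomially many counting queries are needed to sample from an arbitrary distribution on $\{0,1\}^n$. The best known bounds were $\widetilde\Omega(n^{1/3})$ and $\widetilde O(\sqrt n)$. We prove that $\widetilde\Omega(\sqrt n)$ rounds are necessary, even with exact answers and total variation error $0.99$. This settles the question up to logarithmic factors. We obtain the same exponent for diffusion sampling with uniformly accurate denoisers, and for finding a maximal independent set with an independence oracle. Both also match known algorithms.

## 1. Introduction

A word $h\in\{0,1,*\}^n$ describes a subcube of $\{0,1\}^n$, with indicator $1_h$. For a measure $\mu$, write $\mu(f)=\sum_x\mu(x)f(x)$. The *counting oracle* returns the real number $\mu(1_h)$. A conditional marginal, as supplied by an any-order autoregressive model, is a ratio of two such numbers.

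An algorithm submits its queries in rounds. It may be randomized and may perform any measurable computation between rounds. The central question of Anari, Gao and Rubinstein [AGR] is how many rounds are needed to produce a sample.

### Previous results

- **Counting oracles.** [AGR] proved an upper bound of $\widetilde O(n^{2/3})$ rounds and a lower bound of $\widetilde\Omega(n^{1/3})$. Anari, Baronio, Chen, Haqi, Koehler, Li and Vuong [ABC+] improved the upper bound to $O(\sqrt{n\log q}\,\log^3 n)$ expected rounds for distributions on $[q]^n$.
- **Diffusion oracles.** [ABC+] also sample from $\mu*N(0,\sigma^2I)$ in $\widetilde O(\sqrt n)$ rounds of Gaussian denoiser queries, when the radius of $\mu$ and $1/\sigma$ are polynomially bounded. Their algorithm tolerates small pointwise oracle errors. Kou and Wang [KW] proved an $\widetilde\Omega(n^{1/3})$ lower bound for Gaussian mixtures, using oracles that are accurate only in mean square. They also proved a linear bound for exponentially ill-conditioned boxes. The lower bounds of [XP, CW] concern the total number of queries.
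- **Parallel search.** Both $n^{1/3}$ bounds follow a method of Karp, Upfal and Wigderson [KUW]. For finding a maximal independent set with an independence oracle, [KUW] proved bounds of $\widetilde\Omega(n^{1/3})$ and $O(\sqrt n)$ rounds.

### New results

Throughout, $\log=\log_2$, the constant $c>0$ is absolute and sufficiently small, and $n$ is large. Every $o(1)$ tends to zero as $n\to\infty$, uniformly in the other parameters.

**Theorem 1 (exact counting).** *Let $M\ge n$ and*
$$1\le R\le \frac{c\sqrt n}{(\log M)^{3/2}\log^3 n}.$$
*For every algorithm making at most $M$ exact counting queries in $R$ rounds, there is a distribution on $\{0,1\}^n$ from which its output has total variation distance $1-o(1)$.*

Thus polynomially many queries require $\Omega(\sqrt n/\log^{4.5}n)$ rounds. By Markov's inequality, this also holds for expected numbers of rounds and queries. Together with [ABC+], **the answer to the question of [AGR] is $\widetilde\Theta(\sqrt n)$** for every alphabet size $2\le q\le\mathrm{poly}(n)$.

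We derive Theorem 1 from a bound for *weighted* counting. For $z\in[0,1]^n$, let
$$g_\mu(z)=\sum_x\mu(x)\prod_j z_j^{x_j}(1-z_j)^{1-x_j}.$$
A function $\hat g$ is *$\varepsilon$-accurate* if $|\hat g(z)-g_\mu(z)|\le\varepsilon g_\mu(z)$ for every $z$. Let $\mu^\gamma$ be the law obtained from $\mu$ by flipping each bit independently with probability $\gamma$.

**Theorem 2 (weighted counting).** *Let $\lambda\ge\log n$ be an integer and let $1\le R\le c\sqrt n/\lambda^{3/2}$. There is a random triple $(\mu,\hat g,A)$, with $A\subseteq\{0,1\}^n$, such that:*

*(a) With probability $1-o(1)$, $\hat g$ is $2^{-\lambda}$-accurate for $\mu$, and $\mu^\gamma(A)\ge1-o(1)$ for all $\gamma\in[0,1/5]$.*

*(b) Every algorithm making at most $2^\lambda$ queries to $\hat g$ in $R$ rounds outputs a point of $A$ with probability $o(1)$.*

The *Gaussian denoiser* of $\mu$ maps $(s,y)$ to $\mathbb E[X\mid X+N(0,s^2I)=y]$, where $X\sim\mu$.

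**Corollary 3 (diffusion).** *Let $M\ge n$, $0\le\sigma\le1$ and $1\le R\le c\sqrt n/(\log M)^{3/2}$. Consider any algorithm making at most $M$ denoiser queries in $R$ rounds. There are a distribution $\mu$ on $\{\pm1\}^n$ and an approximate denoiser, with Euclidean error at most $1/M$ at every $(s,y)$, for which the output has total variation distance $1-o(1)$ from $\mu*N(0,\sigma^2I)$.*

A separate short argument closes the corresponding gap for parallel search.

**Theorem 4 (search).** *Let $M\ge n$ and $1\le R\le c\sqrt{n/\log M}$. For every algorithm making at most $M$ independence queries in $R$ rounds, there is a down-closed family on $[n]$ in which it finds a maximal set with probability $o(1)$.*

We do not optimize the logarithmic factors. The hard distributions in Theorem 1 have full support and real probabilities. Theorem 2 and Corollary 3 allow quasi-polynomially small errors at polylogarithmic cost, but do not cover exact weighted counts or exact denoisers.

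### Proof ideas

The earlier constructions use $r$ blocks that must be discovered in order. Separating their thresholds requires blocks of length about $r^2$, which gives $r\approx n^{1/3}$.

Our blocks are public and have no order. A sample encodes a large clique of a hidden random graph, with at most one vertex per block. The vertex weights are spread evenly over $L$ dyadic scales, and no query can concentrate the weight on a few scales, apart from polynomially many vertices.

To extend a known clique by $u$ vertices at once, a query needs all $u$ weights to lie in a window of $\widetilde O(u)$ scales. Taking $L=\widetilde\Theta(r)$ makes such extensions exponentially rare in $u$. So blocks of length $\widetilde O(r)$ suffice, and $r\approx\sqrt n$.

Exact answers could still leak information through their low-order digits. We prevent this by applying a small random local operator to the distribution. The exact answers for the perturbed distribution can then be simulated from approximate answers, with no additional rounds.

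### Two standard inequalities

Consider a random graph with independent edges.

**Harris [Har].** An increasing function and a decreasing function of the graph have nonpositive covariance.

**Janson [Jan].** Let $I_\alpha$ indicate that all pairs in a set $P_\alpha$ are edges, and let $X=\sum c_\alpha I_\alpha$ with $c_\alpha\ge0$. Let $\overline\Delta=\sum c_\alpha c_\beta\mathbb E[I_\alpha I_\beta]$, summed over ordered pairs with $P_\alpha\cap P_\beta\ne\emptyset$. Then
$$\Pr[X\le\mathbb EX-t]\le\exp(-t^2/(2\overline\Delta)).$$
This weighted form follows from the unweighted one by repeating sets and rescaling.

## 2. The hard distribution

Sections 2–4 prove Theorem 2. Set
$$Q=2^\lambda\ge n,\qquad \eta=Q^{-2},\qquad \tau=Q^{-8},\qquad b=25\lambda,\qquad p=2^{-b}=Q^{-25},$$
$$r=\left\lfloor\sqrt{n/(1200b)}\right\rfloor,\qquad L=100rb,\qquad m=12L.$$
Then $rm\le n$. For small enough $c$, the hypothesis on $R$ gives
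$$1+Rb<r/4. \tag{1}$$
In particular $r\to\infty$. Fix $r$ disjoint blocks of $m$ coordinates each.

### Vertices and labels

For $i\in[r]$ and $\rho\in\{L+1,\dots,2L\}$, let $V_{i,\rho}$ be a set of $2^\rho$ vertices. Give each of them weight $\pi(v)=2^{-\rho}/L$. Then $V_i=\bigcup_\rho V_{i,\rho}$ has total weight $1$.

A *slab* is a subset of $\{0,1\}^m$ defined by requiring a linear form to lie in an interval. Fix labels $\ell(v)\in\{0,1\}^m$ such that, for all $i,\rho$ and every slab $S$,
$$|\{v\in V_{i,\rho}:\ell(v)\in S\}|\le 2^{\rho+1}\frac{|S|}{2^m}+2n^2. \tag{2}$$

Such labels exist. If they are independent and uniform, the left side is a binomial variable $X$ with $\mathbb Ee^X\le e^{2\mathbb EX}$. Each inequality therefore fails with probability at most $e^{-2n^2}$. The cube has at most $2^{m^2}$ halfspaces, hence at most $2^{2m^2}$ slabs, and a union bound applies.

### The distribution and the set $A$

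Let $G$ be the random $r$-partite graph on $V_1,\dots,V_r$ with edge probability $p$. The empty set and all singletons count as cliques.

To sample from $\mu$, choose a clique $K$ of $G$ with probability proportional to
$$p^{-\binom{|K|}2}\prod_{v\in K}\pi(v).$$
For each $v\in K\cap V_i$, write $\ell(v)$ in block $i$. Fill all other coordinates with independent uniform bits.

A string $x$ *names* $v\in V_i$ if its $i$th block is within Hamming distance $m/4$ of $\ell(v)$. A Hamming ball of this radius is a slab of density at most $e^{-m/8}\le2^{-2L}$. By (2), every string names at most $4n^3$ vertices.

Let $A$ be the set of strings that name all vertices of some clique of size at least $r/4$.

### The weights induced by a query

We will round queries to the grid $\{k2^{-4n}:0<k<2^{4n}\}^n$. For a grid point $z$ and a string $y$ on block $i$, define
$$f_i(y)=\prod_{j\in\text{block }i}(2z_j)^{y_j}(2-2z_j)^{1-y_j}.$$
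This function is positive and has mean $1$ under the uniform measure.

Call a vertex set *admissible* if it has at most one vertex in each $V_i$. For $v\in V_i$ and admissible $K$, put
$$w(v)=\pi(v)f_i(\ell(v)),\qquad w(K)=\prod_{v\in K}w(v),\qquad \mathrm{wt}(K)=p^{-\binom{|K|}2}w(K).$$
These quantities depend on $z$ but not on $G$. With $Z(z)=\sum_{K\text{ clique}}\mathrm{wt}(K)$ and $z_0=(\frac12,\dots,\frac12)$, we have
$$g_\mu(z)=2^{-n}Z(z)/Z(z_0). \tag{3}$$

Call $v$ *exceptional* for $z$ if $w(v)>n^{-5}$, and *ordinary* otherwise.

**Lemma 5.** *For every grid point and every $\alpha>0$:*

1. *There are at most $n^6$ exceptional vertices.*
2. *The sum of $w(v)$ over ordinary vertices with $\alpha/2<w(v)\le\alpha$ is at most $1/(20b)$.*
3. *At most $1/\alpha$ ordinary vertices have $w(v)>\alpha$.*

*Proof.* The set $\{f_i>n^{-5}L2^\rho\}$ is a slab. By Markov's inequality its density is at most $n^5/(L2^\rho)$. Summing (2) over $i$ and $\rho$ gives at most $2rn^5+2n^3\le n^6$ exceptional vertices.

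For part 2, we may assume $\alpha\le n^{-5}$. Fix $i$, and let $\delta_\rho$ be the density of the slab $\{\alpha L2^{\rho-1}<f_i\le\alpha L2^\rho\}$. These slabs are disjoint, so $\sum_\rho\alpha L2^{\rho-1}\delta_\rho\le1$. By (2), the contribution of $V_i$ is at most
$$\alpha\sum_\rho(2^{\rho+1}\delta_\rho+2n^2)\le \frac4L+2n^2L\alpha\le\frac5L.$$
Summing over $i$ gives $5r/L=1/(20b)$.

By part 2, at most $1/(20b\,2^j\alpha)$ ordinary vertices have weight in $(2^j\alpha,2^{j+1}\alpha]$. Summing over $j\ge0$ proves part 3. ∎

## 3. Cores

We split each clique into a core and a remainder whose contribution averages out. The decomposition is modeled on the theory of extension counts in sparse random graphs [Spe].

Fix a grid point, and let $\phi(F)=\mathrm{wt}(F)\tau^{-|F|}$.

- An admissible set $F$ is a *core* if $\phi(F)\ge\phi(F')$ for all $F'\subseteq F$.
- A set $U$ disjoint from $F$ is *light over $F$* if $F\cup U$ is admissible and $\phi(F\cup S)<\phi(F)$ for all nonempty $S\subseteq U$.

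Let $P_F(S)$ be the set of pairs in $F\cup S$ with at least one endpoint in $S$. The inequality defining lightness is equivalent to
$$w(S)\,p^{-|P_F(S)|}<\tau^{|S|}. \tag{4}$$

Define $\Lambda_F=\sum_{U\text{ light over }F}w(U)$, including the term $U=\emptyset$. By (4), a set that is light over $F'$ is light over every subset of $F'$. Hence
$$F\subseteq F'\quad\Longrightarrow\quad\Lambda_{F'}\le\Lambda_F. \tag{5}$$
None of these definitions depends on $G$.

**Lemma 6.** *Every admissible $K$ has a unique partition $K=F\cup U$ such that $F$ is a core and $U$ is light over $F$.*

*Proof.* For existence, take an inclusion-maximal maximizer $F$ of $\phi$ among the subsets of $K$.

Conversely, take any such partition and any $T\subseteq K$. The function $\log\phi$ is supermodular, because $\binom k2$ is convex in $k$. Thus
$$\phi(T)\le\phi(T\cup F)\frac{\phi(T\cap F)}{\phi(F)}\le\phi(T\cup F)\le\phi(F).$$
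The last inequality is strict unless $T\subseteq F$. So $F$ is a maximizer that contains all maximizers, which determines it. ∎

Define
$$Z^*(z)=\sum_{F\text{ a core and a clique}}\mathrm{wt}(F)\Lambda_F.$$
This is a positive, increasing function of $G$.

**Lemma 7.** *With probability $1-o(1)$, every grid point satisfies $|Z(z)-Z^*(z)|\le\eta Z^*(z)$.*

*Proof.* Fix $z$ and an admissible $F$. Let $U$ be a random set that is light over $F$, chosen with probability $w(U)/\Lambda_F$. Define
$$X_F=\mathbb E_U\!\left[p^{-|P_F(U)|}\,\mathbf 1\{P_F(U)\subseteq G\}\right],\qquad\text{so that }\mathbb E_GX_F=1.$$
By Lemma 6, $Z(z)=\sum\mathrm{wt}(F)\Lambda_FX_F$, summed over core cliques. There are at most $2^{5n^2}$ pairs $(z,F)$. It therefore suffices to prove
$$\Pr[|X_F-1|>\eta]\le2e^{-Q^3/4}.$$

Subsets of light sets are light. So $\Pr[S\subseteq U]\le w(S)$ if $S$ is light, and this probability is zero otherwise. By (4), every vertex set $W$ satisfies
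$$\mathbb E_U\!\left[p^{-|P_F(U\cap W)|}\,\mathbf 1\{U\cap W\ne\emptyset\}\right]\le\sum_{\emptyset\ne S\subseteq W}\tau^{|S|}=(1+\tau)^{|W|}-1. \tag{6}$$

*Upper tail.* Expand $\mathbb EX_F^k$ using independent copies $U_1,\dots,U_k$, and put $W_j=\bigcup_{i<j}U_i$. A pair of $P_F(U_j)$ that belongs to an earlier $P_F(U_i)$ lies in $P_F(U_j\cap W_j)$. Applying (6) for $j=k,\dots,1$ gives
$$\mathbb EX_F^k\le\mathbb E\prod_{j=1}^kp^{-|P_F(U_j\cap W_j)|}\le\prod_{j=1}^k(1+\tau)^{r(j-1)}\le e^{\tau rk^2/2}.$$
With $k=Q^5$, Markov's inequality gives
$$\Pr[X_F>1+\eta]\le e^{rQ^2/2-Q^3/2}\le e^{-Q^3/4}.$$

*Lower tail.* We have $P_F(U_1)\cap P_F(U_2)=P_F(U_1\cap U_2)$. By (6), Janson's parameter satisfies $\overline\Delta\le(1+\tau)^r-1\le2\tau r$. Hence
$$\Pr[X_F<1-\eta]\le e^{-\eta^2/(4\tau r)}\le e^{-Q^3/4}.\qquad∎$$

## 4. The lower bound for weighted counting

### The oracle

Given $G$, perform the following experiment independently for each grid point $z$. Each core clique $F$ has an independent Poisson clock of rate $\mathrm{wt}(F)\Lambda_F$. The total rate is $Z^*(z)$. Let $T_z$ be the time of the $N$th ring overall, where $N=Q^7$, and set
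$$\hat g(z)=2^{-n-r}N/T_z.$$
Extend $\hat g$ to $[0,1]^n$ by rounding to a nearest grid point. The whole function is fixed before the algorithm starts.

### Proof of Theorem 2(a)

The variable $T_zZ^*(z)$ is a sum of $N$ independent exponentials of mean one. It lies in $(1\pm\eta)N$ except with probability $2e^{-N\eta^2/4}=2e^{-Q^3/4}$. With probability $1-o(1)$, this and the conclusion of Lemma 7 hold at all grid points. Assume they do.

At $z_0$, every vertex has $w(v)\le2^{-L}<\tau p^r$. So every admissible set is light over $\emptyset$, and $Z^*(z_0)=\Lambda_\emptyset=2^r$. By (3), $\hat g=(1\pm O(\eta))g_\mu$ on the grid.

The empty clique gives $\mu(x)\ge2^{-2n}$ for every $x$, so $g_\mu\ge2^{-2n}$ everywhere. All partial derivatives of $g_\mu$ are bounded by $1$ in absolute value. Rounding therefore adds relative error at most $n2^{-2n}\le\eta$. The total relative error is $O(Q^{-2})\le1/Q$.

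At $z_0$, the expected total weight of cliques of size less than $r/4$ is
$$\sum_{k<r/4}\binom rk\le2^re^{-r/8}.$$
By Markov's inequality, with probability $1-o(1)$ these cliques carry an $o(1)$ fraction of $Z(z_0)$. When $\gamma\le1/5$, the probability that some block receives more than $m/4$ flips is at most $re^{-m/200}=o(1)$. Hence $\mu^\gamma(A)\ge1-o(1)$. ∎

### Recording what the algorithm learns

For part (b), fix the algorithm's coins. We may assume that it queries only grid points and never repeats a query.

We maintain a list of cliques, initially containing only $\emptyset$.

1. At the start of each round, append as singletons the exceptional vertices of all that round's queries.
2. For each query in turn, reveal its first $N$ rings one at a time. Record the time of each ring and append its clique.
3. At the end, append as singletons the vertices named by the output.

The list has at most $J=Q^9$ entries. A *history* is the information revealed up to some step of this procedure. It determines all answers given so far.

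**Lemma 8.** *Condition on a history. If no pair in a set $P$ lies inside a listed clique, then $P\subseteq G$ with probability at most $p^{|P|}$.*

*Proof.* Given $G$, the first $k$ rings $(t_1,F_1),\dots,(t_k,F_k)$ of a query $z$ have density
$$e^{-t_kZ^*(z)}\prod_{j\le k}\mathrm{wt}(F_j)\Lambda_{F_j}\mathbf 1\{F_j\text{ is a clique}\}.$$
The likelihood of the history is a product of such expressions.

So the conditional law of $G$ is obtained by making all pairs inside listed cliques edges, and reweighting the product law of the other pairs by a decreasing function. The claim follows from Harris's inequality. ∎

Suppose a clique $C$ is appended, and let $D$ be the union of the earlier entries. An *accident* is an edge between $C\setminus D$ and $D\setminus C$. No such pair lies in an entry up to and including $C$. By Lemma 8, the probability that an accident ever occurs is at most $(rJ)^2p=o(1)$.

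If there is no accident, the following holds at every step:
$$\text{every clique contained in the union of the list is contained in one entry.} \tag{7}$$
Indeed, take a vertex of the clique whose first appearance is latest, and let $C$ be the entry where it first appears. Any vertex of the clique outside $C$ would give an accident.

### Each round makes little progress

Condition on the history just after step 1 of a round. Let $D$ be the union of the list, $t$ the largest size of an entry, and $\mathcal F$ the family of all subsets of entries.

For a query of this round, call a core clique $K$ a *jump* if $K\cap D\in\mathcal F$ and $|K|>t+b$.

**Lemma 9.** *Any given ring of this query is a jump with conditional probability at most $4Jp$.*

*Proof.* All probabilities are conditional on the history. Every vertex outside $D$ is ordinary.

For $F\in\mathcal F$, put $a(F)=t-|F|$. A set with $a(F)=a$ is obtained from an entry $C$ by deleting exactly $|C|-t+a\le a$ vertices. So there are at most $Jr^a$ such sets.

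*Step 1: new neighbors have bounded weight.* Let $\mathcal B$ be the event that there are $F\in\mathcal F$ and $v\notin D$, with $v$ adjacent to all of $F$, such that
$$w(v)>p^{|F|-a(F)-1}.$$
By Lemma 5(3), each $F$ has at most $p^{a(F)+1-|F|}$ candidates $v$. By Lemma 8, each is adjacent to all of $F$ with probability at most $p^{|F|}$. Thus
$$\Pr[\mathcal B]\le\sum_{a\ge0}Jr^ap^{a+1}\le2Jp.$$

*Step 2: the new vertices of a jump lie in a narrow window.* Suppose $\mathcal B$ fails and $K$ is a jump. Write $F=K\cap D$, $U=K\setminus D$ and $u=|U|$. Then $u>a(F)+b$.

Let $v\in U$. Since $K$ is a core, $\phi(K)\ge\phi(K\setminus\{v\})$, which means $w(v)\ge\tau p^{|K|-1}>p^{|K|}$. Since $\mathcal B$ fails, $w(v)\le p^{|F|-u}$. Therefore $U$ is contained in
$$W_{F,u}=\{v\notin D:\ p^{|F|+u}<w(v)\le p^{|F|-u}\}.$$
This window consists of $2ub$ dyadic intervals. By Lemma 5(2), its weights sum to at most $u/10$. Consequently,
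$$\sum_{U\subseteq W_{F,u},\,|U|=u}w(U)\le\frac{(u/10)^u}{u!}\le2^{-u}. \tag{8}$$

*Step 3: jumps have small total rate.* By (5), outside $\mathcal B$ the total rate of jumps is at most
$$Y=\sum_{F\in\mathcal F}\ \sum_{u>b}\ \sum_{\substack{U\subseteq W_{F,u},\ |U|=u\\F\cup U\text{ a clique}}}\mathrm{wt}(F\cup U)\Lambda_F.$$
We have $\mathrm{wt}(F\cup U)=\mathrm{wt}(F)w(U)p^{-|P_F(U)|}$. Lemma 8 applies to $P_F(U)$, because $U$ is disjoint from $D$. With (8) and $\sum_{u>b}2^{-u}=p$, this gives
$$\mathbb EY\le p\sum_{F\in\mathcal F}\mathrm{wt}(F)\Lambda_F.$$

Let $Z_{\mathcal F}$ be the total rate of the cores in $\mathcal F$. It is determined by the history, and $0<Z_{\mathcal F}\le Z^*(z)$.

Fix an entry $C$. Decompose each $F\subseteq C$ as $F_0\cup U_0$ using Lemma 6. Lightness and (5) give
$$\mathrm{wt}(F)\Lambda_F\le\tau^{|U_0|}\mathrm{wt}(F_0)\Lambda_{F_0}.$$
The sum over $F\subseteq C$ is therefore at most $(1+\tau)^rZ_{\mathcal F}\le2Z_{\mathcal F}$. Summing over entries gives $\mathbb EY\le2JpZ_{\mathcal F}$.

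Given $G$, a ring selects a core clique with probability proportional to its rate. So it is a jump with probability at most $\Pr[\mathcal B]+\mathbb EY/Z_{\mathcal F}\le4Jp$. ∎

### Proof of Theorem 2(b)

With probability at least $1-(rJ)^2p-4J^2p=1-o(1)$, there is no accident and no revealed ring is a jump.

In that case, (7) shows that every ring $K$ has $K\cap D\in\mathcal F$, and hence $|K|\le t+b$. After $R$ rounds, every entry has size at most $1+Rb$, which is less than $r/4$ by (1).

All vertices named by the output are in the final list. By (7), they contain no clique of size at least $r/4$. So the output is not in $A$. ∎

### Proof of Corollary 3

Identify $\{0,1\}$ with $\{-1,+1\}$, and apply Theorem 2 with $\lambda=\lceil3\log M\rceil$. Given $(s,y)$, define $z$ by $z_j/(1-z_j)=e^{2y_j/s^2}$. The posterior probability that $X_j=+1$ is
$$z_j\,g_\mu(z^{j\leftarrow1})/g_\mu(z),$$
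where $z^{j\leftarrow1}$ is $z$ with coordinate $j$ set to $1$.

Thus $n+1$ parallel queries to $\hat g$ implement a denoiser with error at most $6\sqrt n\,2^{-\lambda}\le1/M$. By Theorem 2(b), the sign vector of the algorithm's output lies in $A$ with probability $o(1)$.

The sign vector of a true sample has law $\mu^\gamma$ with $\gamma\le\Pr[N(0,1)>1]<1/5$. It lies in $A$ with probability $1-o(1)$. Averaging over the triples satisfying (a) gives the required instance. ∎

## 5. From approximate answers to exact answers

Identify functions on $\{0,1\}^n$ with $(\mathbb R^2)^{\otimes n}$. Then $1_h=\bigotimes_i\mathbf e_{h_i}$, where
$$\mathbf e_0=(1,0),\qquad \mathbf e_1=(0,1),\qquad \mathbf e_*=(1,1).$$

An *elementary operator* is a tensor product in which each factor is either the identity or a $2\times2$ matrix with one entry $1$ and three entries $0$. Its *degree* is the number of non-identity factors.

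A product of elementary operators is elementary or zero, and its degree is at most the sum of their degrees. An elementary operator of degree at most $d$ maps $1_h$ either to zero or to some $1_{h'}$, where $h'$ differs from $h$ in at most $d$ positions.

### Isolating subcubes with local operators

Linear combinations of subcube indicators can have large cancellations. The next lemma controls them. Its pigeonhole step appears in Chen and Moitra's work on mixtures of subcubes [CM]. Its subsampling step comes from probabilistic polynomials for OR [BRS].

**Lemma 10.** *For $M\ge2$ there is an integer $d$, with $\log M\le d=O(\log M\log n)$, such that the following holds with $\Gamma=(4n+1)^d$.*

*For every set $\mathcal H$ of at most $M$ words, there is a set $\mathcal T$ of at most $\Gamma$ words, with linear functionals $c_\beta$ and operators $P_\beta$ for $\beta\in\mathcal T$, such that every $f\in\mathrm{span}\{1_h:h\in\mathcal H\}$ satisfies*
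$$f=\sum_{\beta\in\mathcal T}c_\beta(f)1_\beta,\qquad P_\beta f=c_\beta(f)1_\beta.$$
*Each $P_\beta$ is a linear combination of elementary operators of degree at most $d$, with absolute coefficients summing to at most $\Gamma$.*

*Proof.* For distinct symbols $a,a'\in\{0,1,*\}$, let $\Pi_{a,a'}$ be the projection that fixes $\mathbf e_a$ and annihilates $\mathbf e_{a'}$. Its entries lie in $\{0,\pm1\}$, and $\Pi_{a,a'}+\Pi_{a',a}=I$.

*Step 1: the expansion.* Build a random complete binary tree of depth $n$. All words of $\mathcal H$ are *alive* at the root.

At a node of depth $i-1$, let $a$ be a most common $i$th symbol among the alive words, breaking ties by a fixed rule. Choose $a'$ uniformly from the other two symbols. The node has two outgoing edges:

- a *major* edge, carrying the symbol $a$ and the projection $\Pi_{a,a'}$;
- a *minor* edge, carrying the symbol $a'$ and the projection $\Pi_{a',a}$.

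A word $h$ dies along an edge if its projection annihilates $\mathbf e_{h_i}$.

Each leaf determines a word $\beta$ and projections $\Pi_1,\dots,\Pi_n$. The operator $\Pi_\beta=\bigotimes_i\Pi_i$ has the form $f\mapsto c_\beta(f)1_\beta$. Summed over all leaves, these operators give the identity.

A minor edge kills at least one third of the alive words. Let $k=\lceil2\log M\rceil$, and let $\mathcal T$ consist of the leaves whose paths have at most $k$ minor edges. Then $|\mathcal T|\le(n+1)^k$. At every other leaf, $\Pi_\beta1_h=0$ for all $h\in\mathcal H$. This proves the expansion.

*Step 2: choosing the tree.* For $\beta\in\mathcal T$ and any $h\in\mathcal H$, alive or not, put
$$B=\{i:\Pi_i\mathbf e_{h_i}=0\},\qquad C=\{i:h_i\ne\beta_i\}\setminus B.$$
Let $B'$ and $C'$ be their restrictions to major edges.

Fix $h$ and the pattern of major and minor edges along the path. Given the earlier choices, a major edge with $h_i\ne a$ contributes to $B'$ or to $C'$ with equal probability. Hence
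$$\mathbb E\big[(3/2)^{|C'|}\,2^{-|B'|}\big]=1.$$
Summing over words and patterns, we can fix a tree in which all these quantities are at most $M(n+1)^k$. Since $\log(3/2)>1/2$, every pair $(\beta,h)$ then satisfies
$$|C|\le2|B|+d_0,\qquad\text{where } d_0=\big\lceil k+2\log(M(n+1)^k)\big\rceil. \tag{9}$$

*Step 3: making the projections local.* Fix $\beta\in\mathcal T$. Let $\overline\Pi_i$ act as $I-\Pi_i$ on coordinate $i$ and as the identity elsewhere. These are commuting projections.

Each $1_h$ is a sum of their joint eigenvectors. The eigenvalue vectors $\zeta\in\{0,1\}^n$ that occur equal $1$ on $B$ and $0$ outside $B\cup C$. The component with $\zeta=0$ is $\Pi_\beta1_h$.

We construct a polynomial $\psi$ with $\psi(0)=1$ that vanishes at all such nonzero $\zeta$, for all $h\in\mathcal H$. It has the form
$$\psi(\zeta)=\prod_{j=1}^{4d_0}\Big(1-\frac1j\sum_{i}\zeta_i\Big)\ \prod_{S\in\mathcal S}\Big(1-\sum_{i\in S}\zeta_i\Big).$$

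If $|B|\le d_0$, then $|B\cup C|\le4d_0$ by (9), and the first product vanishes.

Otherwise $s=|B\cup C|\le4|B|$. It suffices that some $S\in\mathcal S$ meets $B$ exactly once and misses $C$. Choose $j\in\{1,\dots,\lceil\log n\rceil+1\}$ with $\theta=2^{-j}\in(\frac1{4s},\frac1{2s}]$. A set containing each coordinate independently with probability $\theta$ works with probability
$$|B|\theta(1-\theta)^{s-1}\ge1/32.$$
Take $\lceil32\ln M\rceil+1$ independent sets for each $j$. By a union bound, some choice of $\mathcal S$ works for all these words.

Now $P_\beta=\psi(\overline\Pi_1,\dots,\overline\Pi_n)$ agrees with $\Pi_\beta$ on the span. It has $d=O(\log M\log n)$ factors, and $d\ge k$. Each factor is a combination of at most $4n+1$ elementary operators of degree at most one, with coefficients in $[-1,1]$. Expanding the product proves the lemma. ∎

### Proof of Theorem 1

Add the all-$*$ word to the algorithm's first round, increasing $M$ by one. The algorithm can then work with an unnormalized measure. On answers that come from no measure, let it behave arbitrarily within its budget. We may assume its query indicators are linearly independent, since it can compute dependent answers itself.

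Take $d$ and $\Gamma$ from Lemma 10, and note that $M,R\le\Gamma$. Put
$$\lambda=\lceil12\log\Gamma\rceil=O(\log M\log^2n).$$
If the constant in Theorem 1 is small enough, Theorem 2 applies. Let $(\mu,\hat g,A)$ be its triple, and for now fix a triple satisfying (a).

Let $\nu=\mu^{1/5}$. If $h$ has $s$ stars, then $\nu(1_h)=2^sg_\mu(z)$, where $z_j=\frac15,\frac45,\frac12$ for $h_j=0,1,*$ respectively. So one query to $\hat g$ estimates $\nu(1_h)$ with relative error $\Gamma^{-12}$. Also, $\nu(1_h)>0$, and changing one symbol of $h$ changes $\nu(1_h)$ by a factor of at most $5$.

**The perturbed distribution.** Let $\mathcal E$ be the set of elementary operators of degree at most $d$, so $|\mathcal E|\le\Gamma$. Let $\xi=(\xi_E)_{E\in\mathcal E}$ have independent Gaussian coordinates of standard deviation $\Gamma^{-3}$. The identity coordinate has mean $1$, and all others have mean $\Gamma^{-2}$. Define
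$$\Phi f=(\nu(Ef))_{E\in\mathcal E},\qquad \nu_\xi(f)=\langle\xi,\Phi f\rangle.$$

Call $\xi$ *typical* if every coordinate is within $\Gamma^{-2}$ of its mean. This has probability $1-o(1)$ and implies $\|\xi\|\le2$ in Euclidean norm.

Each map $f\mapsto\nu(Ef)$ is a nonnegative measure of mass at most $1$. For typical $\xi$, the measure $\nu_\xi$ is therefore positive, and its non-identity terms have total mass at most $2/\Gamma$. Its normalization gives $A$ probability $1-o(1)$. These normalized measures are our hard instances.

**Approximating $\Phi$.** Let $\mathcal V$ be the span of at most $M$ query indicators. By Lemma 10, for $f\in\mathcal V$ and $\beta\in\mathcal T$,
$$|c_\beta(f)|\,\nu(1_\beta)=|\nu(P_\beta f)|\le\Gamma\|\Phi f\|. \tag{10}$$
In particular, $\Phi$ is injective on $\mathcal V$.

In one round of at most $\Gamma^2$ queries to $\hat g$, obtain estimates $\hat\nu(E1_\beta)$ for all $E\in\mathcal E$ and $\beta\in\mathcal T$. Define a linear map on $\mathcal V$ by
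$$(\hat\Phi f)_E=\sum_{\beta\in\mathcal T}c_\beta(f)\,\hat\nu(E1_\beta).$$
We have $\nu(E1_\beta)\le5^d\nu(1_\beta)\le\Gamma\nu(1_\beta)$. By (10), each coordinate has error at most $\Gamma^{-12}\Gamma^3\|\Phi f\|$. Thus
$$\|\hat\Phi f-\Phi f\|\le\delta\|\Phi f\|\quad\text{for all }f\in\mathcal V,\qquad\text{where }\delta=\Gamma^{-8}. \tag{11}$$

**The simulation.** Fix the algorithm's coins. Let $\mathcal V_j$ be the span of its queries through round $j$, with $\mathcal V_0=\{0\}$.

In round $j$, the simulator computes a map $\hat\Phi_j$ on $\mathcal V_j$ as above. It considers the Gaussian linear functional $f\mapsto\langle\xi',\hat\Phi_jf\rangle$, where $\xi'$ is a fresh copy of $\xi$. It conditions this functional on agreeing with all earlier answers, and samples the new answers from the conditional law. If $\hat\Phi_j$ is not injective, which cannot happen under (a), it stops with an arbitrary output.

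The simulator uses $R$ rounds and at most $R\Gamma^2\le2^\lambda$ queries to $\hat g$.

For a map $\Psi$ that is injective on $\mathcal V_j$, let $\varphi_{\Psi,j}$ be the joint density of $\langle\xi,\Psi1_h\rangle$ over the queries $h$ of the first $j$ rounds. Set $\varphi_{\Psi,0}=1$. A transcript $y$ of answers determines its queries, and there are finitely many possible query sequences. So the true and simulated densities of $y$ are, respectively,
$$\prod_{j=1}^R\frac{\varphi_{\Phi,j}(y)}{\varphi_{\Phi,j-1}(y)}\qquad\text{and}\qquad\prod_{j=1}^R\frac{\varphi_{\hat\Phi_j,j}(y)}{\varphi_{\hat\Phi_j,j-1}(y)}. \tag{12}$$

Suppose $y$ is the true transcript for a typical $\xi$. Fix $j$ and $i\in\{j-1,j\}$. Choose a basis of $\mathcal V_i$ whose image under $\Phi$ is orthonormal. This change of basis does not affect the ratio $\varphi_{\hat\Phi_j,i}/\varphi_{\Phi,i}$.

In these coordinates, $\|y\|\le\|\xi\|\le2$. The two laws are $N(\kappa,\Gamma^{-6}I)$ and $N(\hat\kappa,\Gamma^{-6}\Sigma)$. By (11),
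$$\|\kappa\|\le2,\qquad\|\hat\kappa-\kappa\|\le2\delta,\qquad\|\Sigma-I\|_{\mathrm{op}}\le3\delta.$$
The natural logarithm of their density ratio is therefore
$$-\tfrac12\ln\det\Sigma+\tfrac12\Gamma^6\Big(\|y-\kappa\|^2-(y-\hat\kappa)^{\mathsf T}\Sigma^{-1}(y-\hat\kappa)\Big)=O\big(\delta(M+\Gamma^6)\big)=O(\Gamma^{-2}).$$

Comparing the two expressions in (12) involves $2R$ such ratios. So the densities agree within a factor $1+O(1/\Gamma)$ on a set of transcripts of true probability $1-o(1)$. The true and simulated outputs are thus at total variation distance $o(1)$.

**Conclusion.** By Theorem 2(b), the simulator outputs a point of $A$ with probability $o(1)$. Averaging, there are a triple satisfying (a) and a typical $\xi$ for which the original algorithm, given exact counts for $\nu_\xi$, outputs a point of $A$ with probability $o(1)$. The normalization of $\nu_\xi$ gives $A$ probability $1-o(1)$. ∎

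## 6. Parallel search: proof of Theorem 4

Let $H=R+1$ and $\Delta=\lfloor n/(4H)\rfloor$. We build a random tree of depth $H$ whose level-$j$ nodes are subsets of $[n]$ of size $n_j=n-j\Delta$. The root is $[n]$. Put
$$\theta_j(k)=\prod_{i=0}^{k-1}\frac{n_j-i}{n_{j-1}-i}.$$
This is the probability that a uniformly random $n_j$-subset of a level-$(j-1)$ node contains $k$ specified elements of that node.

Each level-$(j-1)$ node has $N_j=\lceil n^3/\theta_j(j\Delta)\rceil$ children, which are independent uniformly random $n_j$-subsets of it. A set is independent if it is contained in a leaf. The maximal independent sets have size $n_H>(H+1)\Delta$.

Each factor of $\theta_j$ is at most $1-\Delta/n$. So, for small enough $c$,
$$N_j\,\theta_j((j+1)\Delta)\le2n^3e^{-\Delta^2/n}\le M^{-3}. \tag{13}$$

With probability $1-o(1)$, the following hold for every $1\le j\le H$.

**(i)** *Every subset of size at most $j\Delta$ of a level-$(j-1)$ node lies in one of its children.* Each such requirement fails with probability at most $e^{-n^3}$. Since $\theta_j(j\Delta)\ge2^{-n}$, there are only $2^{O(n^2)}$ requirements.

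**(ii)** *Every set of size greater than $(j+1)\Delta$ lies in at most $n$ nodes of level $j-1$.* By (13), the nodes of levels less than $j$ that contain a fixed such set form a branching process with binomial offspring of mean at most $M^{-3}$. If there are more than $n$ of them, the first $n$ explored have at least $n$ children in total. This has probability at most $(eM^{-3})^n$. A union bound over $j$ and the $2^n$ sets applies.

Simulate the algorithm as follows. In round $j$, answer “independent” exactly when the query has size at most $(j+1)\Delta$ and lies in a level-$j$ node. Treat the output as a query in round $H$. The simulated queries of round $j$ depend only on the algorithm's coins and on levels less than $j$.

By (i), a simulated answer can be wrong only if the query has size greater than $(j+1)\Delta$ and lies in a level-$j$ node. Given earlier levels satisfying (ii), this has probability at most $nM^{-3}$ by (13).

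So with probability $1-o(1)$, all simulated answers are correct. In that case the output is either dependent or of size at most $(H+1)\Delta<n_H$, and is not a maximal independent set. Averaging over the tree completes the proof. ∎
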